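\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\textsc{Weakly mixing pseudo-rotations of the two-torus\\ with Diophantine rotation vector}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An area-preserving irrational pseudo-rotation of the two-torus is semi-conjugate to a translation as soon as it has bounded mean motion. We show that smoothness and a Diophantine rotation vector force neither this property nor its measurable counterpart. Arbitrarily close to every translation there is a $C^\infty$ area-preserving pseudo-rotation with Diophantine rotation vector which is minimal, uniquely ergodic and weakly mixing, and whose mean motion is unbounded in all directions. This answers the $C^\infty$ case of a question of J\"ager.
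\end{abstract}

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, and let $F$ be a lift. The rotation set $\rho(F)$ consists of all limits of $(F^{n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$ \cite{MZ}. When it is a single vector $\rho$, one calls $f$ a \emph{pseudo-rotation}, and an \emph{irrational} one if $1,\rho_1,\rho_2$ are rationally independent. The difference between $f$ and the translation $R_\rho$ is measured by the deviations
\begin{equation}
D(n,z)=F^n(z)-z-n\rho,\qquad D_v(n,z)=\langle D(n,z),v\rangle .
\end{equation}
If $D$ is uniformly bounded, $f$ has \emph{bounded mean motion}. This is the hypothesis under which Poincar\'e's theorem extends to dimension two.

\begin{thm}[J\"ager \cite{J09}]
An area-preserving irrational pseudo-rotation of $\T^2$ with bounded mean motion is semi-conjugate to $R_\rho$.
\end{thm}

On the circle, smoothness and arithmetic give much more. By the theorem of Herman and Yoccoz \cite{H79,Y}, a $C^\infty$ diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. On the torus, let
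\[
\DC(\gamma,\tau)=\{\omega\in\R^2 : \dist(\langle k,\omega\rangle,\Z)\ge\gamma|k|^{-\tau}\ \text{ for all } k\in\Z^2\setminus\{0\}\},
\]
and call the vectors of $\DC(\tau)=\bigcup_{\gamma>0}\DC(\gamma,\tau)$ \emph{Diophantine}. KAM theory linearises a smooth pseudo-rotation with $\rho\in\DC(\gamma,\tau)$ if it is close enough to $R_\rho$ in terms of $\gamma$ and $\tau$. The problem is what remains of this without the closeness assumption. Global rigidity questions of this kind are discussed in \cite{H98,FKr}.

Herman \cite{H83} found analytic Diophantine pseudo-rotations with unbounded mean motion. They do not preserve area, and they are skew products over a circle rotation, so one direction has bounded deviations. Wilder behaviour is known for Liouville vectors. There are weakly mixing examples \cite{Fa}, and examples with unbounded deviations in all directions \cite{J08,KK}; see also \cite{WZ,WY,CWZ} for related constructions. J\"ager \cite[Question 3.13]{J08} asked whether deviations can be unbounded in all directions for a $C^\infty$, or even real-analytic, pseudo-rotation with Diophantine rotation vector. We answer the smooth case, with examples that preserve area and are weakly mixing.

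\begin{thm}\label{t.main}
There is a constant $\tau$ with the following property. Let $a_n\ge1$ satisfy $a_n/n\to0$. Then every $C^\infty$-neighbourhood of every translation of $\T^2$ contains an area-preserving $C^\infty$ diffeomorphism $f$ such that:
\begin{enumerate}
\item[(a)] $f$ is a pseudo-rotation with rotation vector $\rho\in\DC(\tau)$;
\item[(b)] $f$ is minimal, uniquely ergodic, and weakly mixing with respect to area;
\item[(c)] for every $v\in\R^2\setminus\{0\}$,
\[
\limsup_{n\to\infty}\ \frac1{a_n}\sup_{z}|D_v(n,z)|=\infty .
\]
\end{enumerate}
\end{thm}

By (b), $f$ has no non-trivial rotation as a factor, not even a measurable one. By (c), the convergence to the rotation vector can be arbitrarily slow in all directions at once. The vectors $\rho$ that occur are dense, but we cannot prescribe them, and the exponent $\tau$ is large. The real-analytic case of J\"ager's question is not settled here.

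The construction is a variant of the Anosov--Katok method \cite{AK,FK}. In the classical scheme the approximating maps are periodic. The next perturbation has to be very small, and this makes the limit vector Liouville. Our approximating maps come instead from flows with a degenerate fixed point, of the type studied by Kochergin \cite{Ko}. They have periodic points and are weakly mixing, and yet their mean rotation vector can be Diophantine. These flows are introduced in Section~\ref{s.cusps}.

The main step, in Section~\ref{s.step}, approximates such a map by another one whose periodic points have a much larger period, of order $q$. We first pass to a nearly periodic map. For this map, a \emph{fixed} smooth function has a resonant Fourier coefficient of size at least $q^{-2}$. Near a Diophantine translation, such a coefficient would be smaller than every power of $q$. As a result, a new degenerate fixed point can be created while the mean rotation vector stays at a distance $q^{-\mathrm{const}}$ from the resonance. The exponent is the same at every stage, and in Section~\ref{s.limit} this yields a Diophantine limit.

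\medskip\noindent\textbf{Notation and terminology.}
All lattices $\Lambda$ contain $\Z^2$, and $\Leb$ is normalised area on $\R^2/\Lambda$. We identify maps of tori with their lifts when no confusion can arise. A \emph{field} is a periodic, divergence-free $C^\infty$ vector field $X$ on $\R^2$, and $\varphi_X^t$ is its flow. We write $X=X_K=(\partial_yK,-\partial_xK)$, where the Hamiltonian $K$ is the sum of a linear and a periodic function.

The \emph{mean} of $X$ corresponds to the cohomology class of $dK$. It is therefore unchanged by area-preserving diffeomorphisms that commute with $\Lambda$, and the bracket of two fields has mean zero. We put $\osc g=\max g-\min g$, and denote empirical measures by $\sigma_m(f,z)=\frac1m\sum_{j=0}^{m-1}\delta_{f^j(z)}$.

\section{Flows with cusps}\label{s.cusps}

\begin{definition}
A zero of $X=X_K$ is a \emph{cusp} if $K=\mathrm{const}\pm(y^2-x^3)$ in some smooth chart around it, not necessarily area-preserving. A \emph{cusp field} has at least one zero, and all its zeros are cusps. We say that $X$ has a \emph{peak} if $\max_\Omega K>\max_{\partial\Omega}K$ for some compact set $\Omega\subset\R^2$.
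\end{definition}

A peak forces a zero, and it persists under $C^0$-small perturbations of the field. Cusp fields arise in the following way.

\begin{lem}\label{l.birth}
Let $(Y_\delta)_{0\le\delta\le\delta_0}$ be a continuous path of $\Lambda$-periodic fields with a common mean. Suppose that $Y_0$ has no zero and that $Y_{\delta_0}$ has a peak. Then for all $k$ and $e>0$ there is a $\Lambda$-periodic cusp field with the same mean which is $e$-close in $C^k$ to some $Y_\delta$.
\end{lem}

\begin{proof}
In a generic smooth one-parameter family of functions on a surface, every degenerate critical point is a birth or death point, that is, a cusp \cite{Ce}. We approximate the path by such a family, changing only the periodic parts of the Hamiltonians. The conditions at the two ends persist. At the first parameter where a zero exists, no zero is non-degenerate, because such a zero would also exist for smaller parameters.
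\end{proof}

Cusps can be removed by a small perturbation, after which orbits pass slowly through their former location.

\begin{lem}\label{l.unfold}
Let $X$ be a $\Lambda$-periodic cusp field. There are $c>0$, a union $\mathcal C\subset\R^2/\Lambda$ of disjoint closed discs around the cusps, and a smooth family of fields $X_\eps$ with $X_0=X$ and $X_\eps=X$ outside $\mathcal C$, such that the following holds for small $\eps>0$.
\begin{enumerate}
\item[(a)] $X_\eps$ has the same mean as $X$, and $|X_\eps|\ge c\eps$.
\item[(b)] A homeomorphism carries the level curves of the Hamiltonian of $X$ to the orbits of $X_\eps$.
\item[(c)] There are points $z_\eps\to z_0$ and a smooth function $\psi:\R^2/\Lambda\to[0,1]$, independent of $\eps$, with $\psi(\varphi_X^{-t}z_0)>0$ for some $t>0$. For $0\le t\le c\eps^{-1/4}$, the points $\varphi^t_{X_\eps}(z_\eps)$ are pairwise distinct and lie in $\mathcal C\setminus\operatorname{supp}\psi$.
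\end{enumerate}
\end{lem}

\begin{proof}
In the chart at each cusp, replace $y^2-x^3$ by $y^2-x^3-\eps\chi_1(x)\chi_2(y)x$, where the $\chi_i\ge0$ are cut-off functions equal to $1$ near $0$. Where $\chi_1\chi_2=1$, the $x$-derivative has modulus at least $\eps$. Elsewhere $|X|$ is bounded below. This gives (a). The new function is strictly decreasing in $x$, so we obtain (b) by sliding points horizontally.

For (c), fix one cusp and a small $x_0>0$. Let $z_\eps$ be the point with $x=x_0$ on the branch of $y^2=x^3+\eps x$ along which the flow approaches the origin. The time needed to reach the origin is at least
\[
c'\int_0^{x_0}\frac{dx}{\sqrt{x^3+\eps x}}\ \ge\ c\eps^{-1/4}.
\]
Take for $\psi$ a bump function around the point with $x=2x_0$ on the backward orbit of $z_0$.
\end{proof}

The next statement belongs to the circle of ideas of Kochergin's mixing theorem \cite{Ko}. We need only weak mixing, which has a short proof.

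\begin{lem}\label{l.wm}
Let $X$ be a $\Lambda$-periodic cusp field whose mean has irrational slope, and let $r\in\Lambda$. Then $R_r\circ\varphi_X^1$ is weakly mixing on $\T^2$. Consequently, $\varphi_X^1$ is weakly mixing on $\R^2/\Lambda$.
\end{lem}

\begin{proof}
Some power of $R_r\circ\varphi^1_X$ is a time map of the flow, so it suffices to show that the flow on $\T^2$ is weakly mixing.

A field without zeros whose mean has irrational slope generates a minimal flow. By Lemma~\ref{l.unfold}(b), the level curves of $K$ therefore form a topological foliation with dense leaves. Take a closed curve transverse to $X$ and parametrise it by $\eta=K$. The return map along the leaves is an irrational rotation $\eta\mapsto\eta+\alpha$ of a circle, whose length we normalise to $1$. Our flow is the special flow over this rotation under the return time $\ell$. The function $\ell$ is smooth outside the finite, non-empty set $\Sigma$ of points that run into a cusp.

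In the chart of a cusp, the time form on a level curve is $\varrho\,|dx/2y|$, with $\varrho>0$ smooth. Let $\chi$ be a cut-off function around the cusp. By scaling, the passage contributes $s^{-1}G_\pm(s)$ to $\ell$ on the level $y^2-x^3=\pm s^6$, where
\[
G_\pm(s)=\int_{y^2-x^3=\pm1}(\chi\varrho)(s^2x,s^3y)\,\Big|\frac{dx}{2y}\Big| .
\]
The measure $|dx/2y|$ is finite on these two curves. By dominated convergence, as $s\to0$ the function $G_\pm$ has a positive limit and $(s\partial_s)^jG_\pm\to0$ for $j\ge1$. Hence
\[
\ell''(\eta)\ \ge\ c\,\dist(\eta,\Sigma)^{-13/6}-C .
\]

Let $N$ be a denominator of the continued fraction of $\alpha$, and put $\ell_N(\eta)=\sum_{j<N}\ell(\eta+j\alpha)$. Orbit segments of length $N$ are $2/N$-dense. So for large $N$ we have $\ell_N''\ge c'N^{13/6}$ on each of the $O(N)$ intervals where $\ell_N$ is smooth. For fixed $\lambda\ne0$, van der Corput's second derivative test gives
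\[
\int e^{2\pi i\lambda\ell_N}\,d\eta=O(N\cdot N^{-13/12})\longrightarrow0 .
\]
The flow is ergodic. If $\lambda$ were an eigenvalue, there would be a measurable $g$ with $|g|=1$ and $e^{2\pi i\lambda\ell_N}=g(\cdot+N\alpha)/g$. The integral would then tend to $1$.
\end{proof}

\section{Creating cusps near a resonance}\label{s.step}

This section is devoted to the following statement. Its essential feature is that $B$ does not depend on $X$ or on $\mathcal N$.

\begin{prop}\label{p.step}
There is an absolute constant $B\ge1$ with the following property. Let $X$ be a $\Lambda$-periodic cusp field whose mean $v$ has irrational slope. Let $\mathcal N$ be a $C^\infty$-neighbourhood of $\varphi_X^1$, and $\mathcal W$ a weak$^*$ neighbourhood of $\Leb$ on $\R^2/\Lambda$. Let $\kappa>0$ be small enough, and let $E\subset(1-\kappa,1+\kappa)$ have positive measure.

Then for every sufficiently large prime $q$ there is $v'\in\Q^2$ with $\dist(v',Ev)\le q^{-1/50}$ such that the following holds. For every $u\in\R^2$ with
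\begin{equation}\label{e.u}
q^{-3B/2}\le|u|\le2q^{-3B/2},\qquad \angle(u,\R v)\ge\pi/4,
\end{equation}
there is a map $G=H\circ R_{v'}\circ\varphi^1_{X'}\circ H^{-1}$ in $\mathcal N$ such that:
\begin{enumerate}
\item[(a)] $H$ is an area-preserving diffeomorphism commuting with $\Lambda$;
\item[(b)] $X'$ is a $(\Lambda+\Z v')$-periodic cusp field with mean $u$;
\item[(c)] for some $m\ge\sqrt q$, we have $\sigma_m(G,z)\in\mathcal W$ for all $z$.
\end{enumerate}
\end{prop}

After a linear change of coordinates we may assume that $\Lambda=\Z^2$ and $v=(v_1,v_2)$ with $v_2>0$. This changes lengths and angles only by bounded factors. The constants $c,C,C_k$ below may depend on $X$ and $E$, but not on $q$ or $u$. The proof needs four lemmas.

Let $a$ be the integer nearest to $qv_1/v_2$, and put $p=(a,q)$ and $\beta=v_2/q$. For large primes $q$ the vector $p$ is primitive, and $\beta p-v=O(1/q)$. Choose a field $W$ with mean $\beta p-v$ which vanishes on $\mathcal C$ and is $O(1/q)$ in every $C^k$ norm. It can be obtained from the constant field by cutting off its Hamiltonian near each disc of $\mathcal C$.

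For small $\eps>0$ put $\tilde X=X_\eps+W$, and let $\tilde\varphi^t$ be its flow. Then $|\tilde X|\ge c\eps$, and Lemma~\ref{l.unfold}(c) holds for $\tilde\varphi^t$ as well. The Hamiltonian $K$ of $\tilde X$ defines a fibration $\T^2\to\R/\beta\Z$, whose fibres are closed orbits in the homology class $p$. Let $P(\eta)$ be the period of the orbit $K=\eta$. Since the total area is $1$, the mean value of $P$ is $1/\beta$. We first adjust $\eps$ so that $P$ is nearly, but not exactly, constant.

\begin{lem}\label{l.twist}
Given $B>0$ and $q$ large, there is $\eps\in[q^{-8},q^{-1/3}]$ for which $\osc P=q^{-B}$. For this choice, the invariant probability measures on the closed orbits of $\tilde X$ converge to $\Leb$ as $q\to\infty$, uniformly in the orbit.
\end{lem}

\begin{proof}
For a smooth function $\chi$, let $P_\chi(\eta)$ be its time integral over the orbit $K=\eta$. Thus $P_1=P$. We have
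\[
\int_0^\beta P_\chi(\eta)e^{-2\pi in\eta/\beta}\,d\eta=\int_{\T^2}\chi\,e^{-2\pi inK/\beta}.
\]
Integrate by parts $k$ times along $Z=\nabla K/|\nabla K|^2$. For $n\ne0$ this gives
\begin{equation}\label{e.fourier}
\Big|\int_{\T^2}\chi\,e^{-2\pi inK/\beta}\Big|\le C_k\Big(\frac{\beta}{|n|\eps^2}\Big)^k .
\end{equation}
If $\chi$ vanishes near the cusps, the factor $\eps^2$ can be omitted.

For $\eps=q^{-1/3}$, the estimate shows that $\osc P$ is smaller than every power of $1/q$. For $\eps=q^{-8}$, Lemma~\ref{l.unfold}(c) gives an orbit of period at least $cq^2$, while the mean of $P$ is $O(q)$. So $\osc P\ge1$ in this case. The first claim follows by continuity in $\eps$.

If $\chi$ vanishes near the cusps, then $P_\chi=\beta^{-1}\int\chi+o(1)$, and hence $P_\chi/P\to\int\chi$ uniformly. Every limit measure thus agrees with $\Leb$ off the cusps. Being a probability measure, it equals $\Leb$.
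\end{proof}

From now on $\eps$ is chosen in this way. Call a family of functions or maps indexed by $q$ \emph{tame} if, for every $k$, its derivatives of order $k$ are bounded by $C_kq^{A(k+1)}$, where $A$ is an absolute constant. In particular, $A$ must not depend on $X$ or $B$. Products and compositions of tame families are tame. So are solutions of tame implicit equations whose Jacobian is bounded below.

\begin{lem}\label{l.coordinates}
There is an area- and orientation-preserving diffeomorphism $h$ of $\T^2$, in coordinates $(I,\theta)$, such that $h^*\tilde X=P^{-1}\partial_\theta$, where $P$ is now a function of $I$. Moreover, $Dh$ and $1/P$ are tame.
\end{lem}

\begin{proof}
We use only that $\eps\ge q^{-8}$ and $\osc P\le1$. The vector field $Z$ is tame. The bracket $[Z,\tilde X]$ annihilates $K$, so it equals $b\tilde X$ with $b$ tame. Hence, for every function $g$,
\begin{align*}
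\tilde X(g\circ\tilde\varphi^t)&=(\tilde Xg)\circ\tilde\varphi^t,\\
Z(g\circ\tilde\varphi^t)&=(Zg)\circ\tilde\varphi^t+\big((\tilde Xg)\circ\tilde\varphi^t\big)\int_0^tb\circ\tilde\varphi^s\,ds .
\end{align*}
Applied to a product, each of these rules adds one derivative to one factor, and at most one new factor $b$ and one integration. So for fixed $g$ and $|t|\le q^2$, a word of length $k$ in $\tilde X$ and $Z$ applied to $g\circ\tilde\varphi^t$ is $O(q^{Ak})$, with $A$ absolute. The coordinate fields are combinations of $\tilde X$ and $Z$ with tame coefficients. Therefore $(t,z)\mapsto\tilde\varphi^t(z)$ is tame for $|t|\le q^2$. By \eqref{e.fourier}, $P$ is tame as well.

Fix a short segment outside $\mathcal C$ that is transverse to $X$. Parametrise it as $\Gamma(\eta)$ by the values of $K$, normalised to vanish at its midpoint. For $|\eta|\le2\beta$, the points $\Gamma(\eta)$ and $\Gamma(\eta-\beta)$ are distinct and lie on the same orbit. So $\tilde\varphi^{\ell(\eta)}\Gamma(\eta)=\Gamma(\eta-\beta)$ for a unique $\ell(\eta)\in(0,P(\eta))$. By the implicit function theorem, $\ell$ is tame.

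Let $s$ be a fixed smooth function equal to $0$ near $0$ and to $1$ near $1$. For $0\le\eta\le\beta$, put
\[
I=\int_0^\eta P,\qquad h(I,\theta)=\tilde\varphi^{\,\theta P(\eta)+s(\eta/\beta)\ell(\eta)}\big(\Gamma(\eta)\big).
\]
This defines a tame diffeomorphism of $\T^2$ with $h^*\tilde X=P^{-1}\partial_\theta$. It pulls the area form back to $\pm dI\wedge d\theta$. We reverse $I$ if necessary.
\end{proof}

Fix an absolute constant $A\ge3$ that serves in the tame bounds of Lemma~\ref{l.coordinates}, and put
\[
B=20A .
\]
We write $g\prec q^{b}$ if $\|g\|_{C^k}\le C_kq^{b+Ak}$ for all $k$. Exponents add under products, and each derivative costs a factor $q^A$. The relation is preserved by composition with maps $\Id+U$ with $U\prec q^{-A}$, and by pull-back under flows, up to time one, of fields $U\prec q^{-A}$. If a family of fields $V$ is bounded in $C^\infty$, then $h^*V\prec q^A$.

The next lemma is where the cusp is used. There is an orbit that meets $\operatorname{supp}\psi$ in the past and then avoids it for a long time. Its Fourier transform is thus a holomorphic function in a half-plane, and such a function cannot be very small on a set of positive measure.

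\begin{lem}\label{l.resonance}
For large $q$ there is a positive integer $m$ with $\dist(1/(\beta m),E)\le Cq^{-1/40}$ such that
\[
S(I)=\int_0^1\psi(h(I,\theta))\,e^{-2\pi im\theta}\,d\theta
\qquad\text{satisfies}\qquad \max|S|\ge q^{-2}.
\]
\end{lem}

\begin{proof}
For $\operatorname{Im}\zeta>0$, let
\[
L_q(\zeta)=\int_0^\infty e^{2\pi i\zeta t}\,\psi(\tilde\varphi^{-t}z_\eps)\,dt .
\]
As $q\to\infty$, these functions converge locally uniformly to the function $L$ defined in the same way from $X$ and $z_0$. By Lemma~\ref{l.unfold}(c), $L$ is not identically zero.

The set $E^{-1}=\{1/\mu:\mu\in E\}$ has positive measure. Near one of its density points we can therefore choose $\zeta_0$ in the upper half-plane such that $L(\zeta_0)\ne0$ and the harmonic measure of $E^{-1}$ seen from $\zeta_0$ exceeds $1/2$.

Put $T=q^{1/20}$. The function $L_q(\cdot+i/T)$ is bounded by $T$ on the closed upper half-plane. The two-constants theorem gives
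\[
|L_q(\zeta_0+i/T)|^2\le T\sup_{\lambda\in E^{-1}}|L_q(\lambda+i/T)| .
\]
Hence some $\lambda\in E^{-1}$ satisfies $|L_q(\lambda+i/T)|\ge c/T$.

Let $w$ be a fixed Schwartz function with $w(s)=e^{2\pi s}$ for $s\le0$ and $w(s)=0$ for $s\ge1$. Since $c\eps^{-1/4}\ge cq^{1/12}\ge T$, we have $\psi(\tilde\varphi^tz_\eps)=0$ for $0\le t\le T$. Let $P_0$ be the period of $z_\eps$, and write $\psi(\tilde\varphi^tz_\eps)=\sum_nc_ne^{2\pi int/P_0}$. Then
\begin{align*}
L_q(\lambda+i/T)&=\int_\R w(t/T)\,e^{-2\pi i\lambda t}\,\psi(\tilde\varphi^tz_\eps)\,dt\\
&=T\sum_nc_n\,\hat w\big(T(\lambda-n/P_0)\big).
\end{align*}
We have $|c_n|\le1$ and $P_0=O(q)$. So the terms with $|\lambda-n/P_0|>T^{-1/2}$ contribute less than any power of $1/q$, and there are $O(q)$ other terms. One of these, with index $n=m$, has $|c_m|\ge c/(T^2q)\ge q^{-2}$.

Finally, $|c_m|$ is the value of $|S|$ on the orbit of $z_\eps$. As $P_0=1/\beta+O(q^{-B})$, we also have $\beta m=\lambda+O(T^{-1/2})$.
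\end{proof}

Note that $m$ is comparable to $q$. The last ingredient is classical averaging (see for instance \cite{Ne}), with a count of the powers of $q$. On $\T^2\times\T^1$, with coordinates $(I,\theta,t)$, let $\mathcal D=\partial_t+m^{-1}\partial_\theta$. All orbits of $\mathcal D$ have period $m$, and we denote the average along them by $\langle\cdot\rangle$.

\begin{lem}\label{l.averaging}
Let $Y=Y_t$ be a time-dependent field of period $1$ in $t$, with mean independent of $t$. Suppose $Y\prec q^{-b}$ with $b\ge4A$. For every $N$ there is a $1$-periodic family $\Phi=\Phi_t$ of area-preserving diffeomorphisms such that
\[
\Phi^*(\mathcal D+Y)=\mathcal D+\bar Y+\mathcal E ,
\]
where $\bar Y$ is a $\mathcal D$-invariant field with the same mean as $Y$, and
\[
\Phi-\Id\prec q^{A-b},\qquad \bar Y-\langle Y\rangle\prec q^{2A-2b},\qquad \mathcal E\prec q^{-N}.
\]
For fixed $q$, the field $\bar Y$ depends continuously on $Y$.
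\end{lem}

\begin{proof}
Suppose we have reached the form $\mathcal D+\bar Y+\mathcal E$, with $\bar Y\prec q^{-b}$ invariant and $\mathcal E\prec q^{-e}$ for some $e\ge b$. At the start, $\bar Y=0$ and $\mathcal E=Y$. The field
\[
U=-\frac1m\int_0^m(m-s)\,(\mathcal E-\langle\mathcal E\rangle)\circ\varphi_{\mathcal D}^s\,ds
\]
satisfies $[\mathcal D,U]=\mathcal E-\langle\mathcal E\rangle$ and $U\prec q^{A-e}$. Pull back by $\varphi_U^1$, which acts on each torus $t=\mathrm{const}$ separately. The result is $\mathcal D+(\bar Y+\langle\mathcal E\rangle)+\mathcal E'$, where
\[
\mathcal E'=\int_0^1(\varphi_U^s)^*\big[U,\ \bar Y+\mathcal E-(1-s)(\mathcal E-\langle\mathcal E\rangle)\big]\,ds\ \prec\ q^{2A-b-e}.
\]
The field $\mathcal E'$ is divergence-free and has mean zero for each $t$. Every step gains a factor $q^{2A-b}$, so a number of steps independent of $q$ suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.step}]
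Put $\mu=1/(\beta m)$ and $v'=p/m=\mu\beta p$. By Lemma~\ref{l.resonance}, $\dist(v',Ev)\le q^{-1/50}$ for large $q$. Let $u$ satisfy \eqref{e.u}. For $0\le\delta\le2q^{3-B}$, consider the time-periodic field
\begin{equation}\label{e.V}
V^\delta_t=\mu\tilde X+u+\delta\cos(2\pi t)\,X_\psi .
\end{equation}
If $\kappa$ is small and $q$ is large, this is as close as we like to $X$ in $C^\infty$.

\medskip\noindent\emph{The averaged field.}
The function $\mu/P$ has mean $\mu\beta=1/m$ with respect to $I$. So we can write $\mu/P=1/m-\Theta'(I)$ with $\Theta$ periodic. Lemma~\ref{l.twist} gives $cq^{-B-2}\le\|\Theta'\|_{C^0}\le q^{-B}$. Interpolating between this upper bound and the tame bounds on $C^j$ norms, with $j$ large, we get $\Theta'\prec q^{1-B}$. Landau's inequality $\|\Theta'\|_{C^0}^2\le C\osc\Theta\,\|\Theta''\|_{C^0}$ then yields
\begin{equation}\label{e.Theta}
cq^{-23A}\le cq^{-B-A-5}\le\osc\Theta\le q^{-B}.
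\end{equation}

In the coordinates $(I,\theta)$ we have $h^*V_t^\delta=m^{-1}\partial_\theta+Y^\delta_t$, where
\[
Y^\delta_t=X_\Theta+h^*u+\delta\cos(2\pi t)\,X_{\psi\circ h}\ \prec\ q^{-18A}.
\]
Apply Lemma~\ref{l.averaging} with $b=18A$ and a large $N$, to be fixed below. The invariant field has the form $\bar Y^\delta(I,\theta-t/m)$, where $\bar Y^\delta$ has period $1/m$ in $\theta$. Averaging the last term of $Y^\delta$ retains only the harmonics $\pm m$ of $\psi\circ h$. Therefore
\begin{equation}\label{e.avg}
\bar Y^\delta=X_{\mathcal K_\delta}+\langle h^*u\rangle+O(q^{-34A}),
\end{equation}
where
\[
\mathcal K_\delta(I,\theta)=\Theta(I)+\delta\operatorname{Re}\big(S(I)e^{2\pi im\theta}\big).
\]

\medskip\noindent\emph{There is no zero for $\delta=0$.}
Let $M\in\mathrm{SL}(2,\Z)$ be the linear part of $h$. Its second column is $p$. The field $\langle h^*u\rangle$ is the average of $h^*u$ over $\theta$. Its $I$-component is the flux of $h^*u$ through a circle $I=\mathrm{const}$, which equals $\det(u,p)$. By \eqref{e.u}, this number has modulus at least $cq^{1-30A}$. The field $X_\Theta$ has no $I$-component. So \eqref{e.avg} shows that $\bar Y^0$ does not vanish.

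\medskip\noindent\emph{There is a peak for some $\delta$.}
Let $g_\delta=\Theta+\delta|S|$, $\delta_1=q^{3-B}$ and $d=\frac13\osc\Theta$. Since $\Theta=2g_{\delta_1}-g_{2\delta_1}$, there is $\delta_0\in\{\delta_1,2\delta_1\}$ such that $g=g_{\delta_0}$ has $\osc g\ge d$. Let $(I_-,I_+)$ be a component of $\{g>\max g-d\}$ containing a maximum point of $g$. Its length is at most $1$.

By Lemma~\ref{l.resonance} and \eqref{e.Theta}, $\delta_0\max|S|\ge q\osc\Theta$. It follows that
\[
\delta_0|S|\ \ge\ \delta_0\max|S|-\osc\Theta-d\ \ge\ \tfrac12\delta_0\max|S|\ \ge\ d
\qquad\text{on } [I_-,I_+].
\]
On this interval, $S$ thus has a continuous argument, with derivative $O(q^{A+2})$. Consider the region
\[
\Omega=\{(I,\theta)\in\R^2: I_-\le I\le I_+,\ |2\pi m\theta+\arg S(I)|\le\pi\}.
\]
Its diameter is $O(q^{2A})$. The maximum of $\mathcal K_{\delta_0}$ on $\Omega$ is $\max g$. On the two sides $I=I_\pm$ we have $\mathcal K_{\delta_0}\le g=\max g-d$. On the other two sides, $\mathcal K_{\delta_0}=g-2\delta_0|S|\le\max g-d$.

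The remaining terms of \eqref{e.avg} form a field of size $O(q^{-29A})$. Its Hamiltonian oscillates by $O(q^{-27A})$ on $\Omega$, which is much less than $d$ by \eqref{e.Theta}. Hence $\bar Y^{\delta_0}$ has a peak.

\medskip\noindent\emph{Definition of $G$.}
Apply Lemma~\ref{l.birth} on the quotient of $\T^2$ by $\theta\mapsto\theta+1/m$. We obtain $\delta\in[0,\delta_0]$ and a cusp field $X''$ with the same mean and periods as $\bar Y^\delta$, and as close to it as we wish.

Replace $\bar Y^\delta(I,\theta-t/m)+\mathcal E$ by $X''(I,\theta-t/m)$, and return to the original coordinates by $h\circ\Phi_t$. For each $k$, this change of coordinates multiplies $C^k$ norms by at most a power of $q$ that does not depend on $N$. So, given $k$, we can fix $N$ such that the resulting field differs from $V^\delta$ by $o(1)$ in $C^k$. Its time-one map $G$ therefore lies in $\mathcal N$.

The time-one map of $m^{-1}\partial_\theta+X''(I,\theta-t/m)$ is $R_{(0,1/m)}\circ\varphi^1_{X''}$. Put $H=h\circ\Phi_0\circ M^{-1}$ and $X'=M_*X''$. As $M(0,1/m)=v'$, we get $G=H\circ R_{v'}\circ\varphi^1_{X'}\circ H^{-1}$. The mean of $X''$ is that of $h^*u$, namely $M^{-1}u$. This proves (a) and (b).

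\medskip\noindent\emph{Equidistribution.}
The fields $X''$ and $X_\Theta$ are $O(q^{-18A})$, the map $\Phi_0-\Id$ is $O(q^{-17A})$, and $Dh=O(q^A)$. Hence for $0\le j\le m$, the point $G^j(z)$ is within $o(1)$ of $\tilde\varphi^{\mu j}(z)$, uniformly in $z$ and $j$.

Let $\nu$ be a limit of measures $\sigma_m(\tilde\varphi^{\mu},z)$ along a sequence with $\kappa\to0$ and $q\to\infty$. It is invariant under $\varphi_X^1$. Since $\mu m=1/\beta$ equals the period of $z$ up to $o(1)$, Lemma~\ref{l.twist} gives
\[
\int_0^1(\varphi_X^t)_*\nu\,dt=\Leb .
\]
By Lemma~\ref{l.wm}, $\Leb$ is ergodic for $\varphi^1_X$, and so it is extremal among the invariant measures. Thus $\nu=\Leb$. It follows that (c) holds when $\kappa$ is small and $q$ is large.
\end{proof}

\section{Diophantine rotation vectors}\label{s.limit}

We now iterate Proposition~\ref{p.step}. Put $\tau=400B$. Two exponents play a role. Almost every vector lies in $\DC(3)$, and this controls the resonances of order below a small power of $q$. The large exponent $\tau$ leaves room to avoid all the others.

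For $0<\gamma\le1$, call a pair $(r,v)\in\Q^2\times\R^2$ \emph{$\gamma$-admissible} if the set
\[
\{\mu\in\R: r+\mu v\in\DC(\gamma,\tau)\cap\DC(3)\}
\]
has positive measure in every neighbourhood of $1$. In that case $v$ has irrational slope, and $r+v$ lies in the closed set $\DC(\gamma,\tau)$. Conversely, fix $r$. Polar coordinates and Lebesgue's density theorem show that $(r,v)$ is $\gamma$-admissible for almost every $v$ with $r+v\in\DC(\gamma,\tau)$.

\begin{definition}
A \emph{$\gamma$-model} is a map $F=H\circ R_r\circ\varphi_X^1\circ H^{-1}$ of $\R^2$ of the following kind. The diffeomorphism $H$ preserves area and commutes with $\Z^2$, and $X$ is a cusp field which is periodic under some lattice $\Lambda\ni r$. The mean $v$ of $X$ makes an angle of at most $\pi/18$ with a coordinate axis, called the \emph{axis} of the model, and $(r,v)$ is $\gamma$-admissible.
\end{definition}

By Lemma~\ref{l.wm}, a model induces a weakly mixing map of $\T^2$. It also satisfies
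\begin{equation}\label{e.flux}
\int_{\T^2}(F-\Id)=r+v .
\end{equation}
If $z$ is the image under $H$ of a cusp, then
\begin{equation}\label{e.periodic}
F^k(z)=z+kr\qquad\text{whenever } kr\in\Z^2 .
\end{equation}

\begin{lem}\label{l.next}
Let $F$ be a $\gamma$-model and let $0<\gamma'<\gamma$. Then $F$ is the $C^\infty$-limit of a sequence of $\gamma'$-models $F_j$ whose axis is the other coordinate axis. Moreover, there are integers $m_j$ such that $\sigma_{m_j}(F_j,z)\to\Leb$ on $\T^2$, uniformly in $z$.
\end{lem}

\begin{proof}
Fix $\mathcal N$, $\mathcal W$ and $\kappa$ as in Proposition~\ref{p.step}. By admissibility, there is $\gamma_*>0$ such that
\[
E=\{\mu\in(1-\kappa,1+\kappa): r+\mu v\in\DC(\gamma,\tau)\cap\DC(\gamma_*,3)\}
\]
has positive measure. For large $q$ the proposition provides $v'$, and we put $r'=r+v'$. Let $s=q^{-3B/2}$. Let $\mathcal U$ be the set of vectors $u$ with $s\le|u|\le2s$ that make an angle of at most $\pi/18$ with the other axis. These vectors satisfy \eqref{e.u}, and $\mathcal U$ has area at least $cs^2$.

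We claim that $r'+u\in\DC(\gamma',\tau)$ for a subset of $\mathcal U$ of positive measure. There is $\omega\in r+Ev$ with $|r'+u-\omega|\le3q^{-1/50}$ for all $u\in\mathcal U$. For $0<|k|\le q^{1/250}$ we have
\[
|\langle k,r'+u-\omega\rangle|\le3q^{-4/250},\qquad
\dist(\langle k,\omega\rangle,\Z)\ge\gamma_*q^{-3/250}.
\]
For these $k$ and large $q$, it follows that
\[
\dist(\langle k,r'+u\rangle,\Z)\ \ge\ (1-o(1))\dist(\langle k,\omega\rangle,\Z)\ \ge\ \gamma'|k|^{-\tau}.
\]
Each of the remaining $k$ excludes a subset of $\mathcal U$ of area at most $Cs|k|^{-\tau}$. The total excluded area is $O(sq^{-(\tau-2)/250})$. This is $o(s^2)$, because $\tau-2>375B$. The claim follows.

We can thus choose $u\in\mathcal U$ such that $(r',u)$ is $\gamma'$-admissible. Let $G=H'\circ R_{v'}\circ\varphi^1_{X'}\circ H'^{-1}$ be the map given by the proposition. Since $H'$ commutes with $R_r$, the map
\[
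H\circ R_r\circ G\circ H^{-1}=(HH')\circ R_{r'}\circ\varphi^1_{X'}\circ(HH')^{-1}
\]
is a $\gamma'$-model. Letting $\mathcal N$ and $\mathcal W$ shrink and $q\to\infty$, we obtain $F_j\to F$ and $m_j\to\infty$.

Let $\nu$ be any limit of measures $\sigma_{m_j}(F_j,z_j)$ on $\T^2$. It is $F$-invariant. By Proposition~\ref{p.step}(c), $(H^{-1})_*\nu$ projects to $\Leb$ under the finite covering $\T^2\to\R^2/\Lambda$. So $\nu$ is absolutely continuous, and $\nu=\Leb$ by ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We first find a model in the given neighbourhood. Choose $r_0\in\Q^2$ close to the given translation vector, and let $\Lambda=\Z^2+\Z r_0$. Take a $C^\infty$-small, $\Lambda$-periodic field $Y$ with mean zero and a peak. Then take $v_0\neq0$ so small that $v_0+Y$ still has a peak. We can choose $v_0$ within the angle $\pi/18$ of the horizontal axis, and such that $(r_0,v_0)$ is $\gamma$-admissible for some $\gamma$. Lemma~\ref{l.birth}, applied to the path $v_0+\delta Y$ with $0\le\delta\le1$, gives a $\gamma$-model $F_0$ in the neighbourhood.

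Put $\gamma_n=(1+2^{-n})\gamma/2$, and let $(\chi_i)$ be a dense sequence in $C(\T^2)$. Fix a complete metric for the $C^\infty$ topology on lifts of area-preserving diffeomorphisms. Let $\mathcal B_0$ be a closed ball around $F_0$ inside the given neighbourhood.

We construct $\gamma_n$-models $F_n$, with data $(r_n,v_n)$ and alternating axes, and nested closed balls $\mathcal B_n$ centred at $F_n$ with radii tending to zero. For $n\ge1$, we require that there are a point $z_n$ and integers $k_n,l_n,m_n$, with $k_n|v_n|\ge n\,a_{k_n}$ and $k_n\ge n$, such that every $F\in\mathcal B_n$ and its projection $f$ satisfy:
\begin{enumerate}
\item[(i)] $\big|\int(F-\Id)-(r_n+v_n)\big|<|v_n|/10$;
\item[(ii)] $|F^{k_n}(z_n)-z_n-k_nr_n|<1$;
\item[(iii)] $\big|\int(\chi_i\circ f^{l_n})\,\chi_j-\int\chi_i\int\chi_j\big|<1/n$ for $i,j\le n$;
\item[(iv)] $\max_z\big|\int\chi_i\,d\sigma_{m_n}(f,z)-\int\chi_i\big|<1/n$ for $i\le n$.
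\end{enumerate}
Given $F_{n-1}$, Lemma~\ref{l.next} provides $F_n$ in the interior of $\mathcal B_{n-1}$ which satisfies (iv). It satisfies (i) by \eqref{e.flux}. It satisfies (ii) by \eqref{e.periodic}, and we can take $k_n$ as large as required because $a_k/k\to0$. It satisfies (iii) for some $l_n$ because it is weakly mixing. All four conditions are open, so they hold on a small ball $\mathcal B_n$.

Let $F$ be the common point of the balls $\mathcal B_n$, and let $f$ be its projection. By (iv), $\Leb$ is the only invariant probability measure of $f$. It has full support, so $f$ is minimal. By (iii), $f$ has no non-constant eigenfunction. This proves (b).

Unique ergodicity implies that $f$ is a pseudo-rotation with $\rho=\int(F-\Id)$. By \eqref{e.flux}, $\rho=\lim(r_n+v_n)$. All the vectors $r_n+v_n$ lie in the closed set $\DC(\gamma/2,\tau)$, which proves (a).

Finally, let $v$ be a unit vector. It makes an angle of at most $\pi/4$ with one of the two axes. Hence $|\langle v_n,v\rangle|\ge|v_n|/2$ for all even $n$ or for all odd $n$. For these $n$, conditions (i) and (ii) give
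\[
|D_v(k_n,z_n)|\ \ge\ k_n|\langle r_n-\rho,v\rangle|-1\ \ge\ \tfrac25k_n|v_n|-1\ \ge\ \tfrac25\,n\,a_{k_n}-1 .
\]
This proves (c).
\end{proof}

\begin{remark}
The proof depends on the $C^\infty$ category in two ways. It uses cut-off functions, and it discards the remainder $\mathcal E$ of Lemma~\ref{l.averaging}, which need not be small on a fixed complex neighbourhood of the torus. It also depends on the choice of $\rho$, which is approximated by the rational vectors $r_n$ to a high, though fixed, polynomial order.
\end{remark}

\begin{question}
Can the examples of Theorem~\ref{t.main} be real-analytic? Can a smooth area-preserving pseudo-rotation with badly approximable rotation vector be weakly mixing?
\end{question}

\end{document}
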